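# Bounded-degree Max-kXOR: beating the random assignment with quasi-polynomial loss in the arity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barak et al. showed that, for odd $k$, one can satisfy a $\frac12+e^{-O(k)}/\sqrt D$ fraction of the equations in any Max-$k$XOR instance of degree $D$. Their algorithm is randomized and runs in time $\mathrm{poly}(n,m,e^k)$. We improve the guarantee to $\frac12+e^{-O(\log^2k)}/\sqrt D$, with a deterministic algorithm that runs in time $\mathrm{poly}(n,m,k)$. More generally, for every polynomial $f$ of degree $k$ on the Boolean cube, we find a point where $f$ deviates from its mean by at least $e^{-O(\log^2k)}\,\mathrm{Var}(f)/\sqrt{\max_i\mathrm{Inf}_i(f)}$.

## 1. Introduction

A Max-$k$XOR instance consists of $m$ equations $\prod_{i\in S_\ell}x_i=b_\ell$ over $x\in\{\pm1\}^n$, with distinct scopes $S_\ell$ of size $k$. It has degree at most $D$ if each variable occurs in at most $D$ equations. Let $\mathrm{val}(x)$ be the fraction of equations satisfied by $x$. The *advantage* of $x$ is $\mathrm{val}(x)-\frac12$.

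For $f=\sum_S\hat f(S)x^S$, write $\mathrm{Var}(f)=\sum_{S\ne\emptyset}\hat f(S)^2$ and $\mathrm{Inf}_i(f)=\sum_{S\ni i}\hat f(S)^2$.

### Previous results

Håstad [Hås00] obtained advantage $\Omega_k(1/D)$. Farhi, Goldstone and Gutmann [FGG14] improved on this for $k=3$ with a quantum algorithm. Barak et al. [B+15] obtained advantage $e^{-O(k)}/\sqrt D$ for all odd $k$, by making a theorem of Dinur, Friedgut, Kindler and O'Donnell [DFKO07] constructive.

The dependence on $D$ is optimal, since regular instances with random signs have maximum advantage $O(\sqrt{k/D})$. To my knowledge, $e^{-O(k)}/\sqrt D$ has remained the best worst-case guarantee; see the recent account in [KSE26]. The large-$k$ analysis of local algorithms in [MH21] needs random signs or structural assumptions.

The dependence on $k$ is tied to the Aaronson–Ambainis problem [AA14], which asks for lower bounds on $\max_i\mathrm{Inf}_i(f)$ when $f$ has degree $k$ and $|f|\le1$. Two bounds are relevant.

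* With the optimal exponent $2$ on the variance, the bound is $e^{-O(k)}\mathrm{Var}(f)^2$ [OZ16, DMP19].
* Turturean [Tur26] recently proved the Aaronson–Ambainis conjecture, with the bound $\Omega(\mathrm{Var}(f)^{5/2}/k^6)$. See also [BDST26, HMP26].

For Max-$k$XOR, the second bound gives the existence of an assignment with advantage $\Omega(k^{-2}D^{-1/3}m^{-1/6})$. This tends to zero as the instance grows. The proof uses determinants of exponential size and does not supply an efficient algorithm.

### New results

Throughout, $k\ge2$ and all implicit constants are absolute. Running time counts operations on real numbers: arithmetic, comparisons, square roots and exponentials. The general algorithm of [B+15] also assumes exact real arithmetic.

**Theorem 1.** There are a constant $C$ and a deterministic algorithm with the following guarantee. Given the $m$ nonzero coefficients of a nonconstant multilinear polynomial $f$ of degree at most $k$, it finds in time $\mathrm{poly}(n,m,k)$ a point $x\in\{\pm1\}^n$ with
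$$|f(x)-\hat f(\emptyset)|\ \ge\ e^{-C\log^2k}\,B(f),$$
where
$$B(f):=\sum_{S\neq\emptyset,\ \hat f(S)\ne0}\frac{\hat f(S)^2}{\max_{i\in S}\sqrt{\mathrm{Inf}_i(f)}}\ \ge\ \frac{\mathrm{Var}(f)}{\sqrt{\max_i\mathrm{Inf}_i(f)}}.$$

**Corollary 2.** Given a Max-$k$XOR instance of degree at most $D$, one can deterministically find, in time $\mathrm{poly}(n,m,k)$, an assignment with
$$\Big|\mathrm{val}(x)-\frac12\Big|\ \ge\ \frac{e^{-O(\log^2k)}}{\sqrt D}.$$
For odd $k$, the absolute value can be removed.

*Proof.* Take $f=\sum_\ell b_\ell x^{S_\ell}$. Then $\mathrm{val}=\frac12+\frac f{2m}$, $\mathrm{Var}(f)=m$ and $\mathrm{Inf}_i(f)\le D$. For odd $k$, output the better of $x$ and $-x$. ∎

This improves Theorem 1.1 of [B+15] in three ways. The loss in $k$ drops from exponential to quasi-polynomial. The running time becomes polynomial in $k$. The algorithm is deterministic, which was left open there for general $k$. I do not know whether the loss can be made polynomial.

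Theorem 1 also immediately gives the following.

**Corollary 3.** Every $f:\{\pm1\}^n\to[-1,1]$ of degree at most $k$ satisfies $\max_i\mathrm{Inf}_i(f)\ge e^{-O(\log^2k)}\mathrm{Var}(f)^2$.

This improves on [OZ16, DMP19] and is incomparable with [Tur26]. I have not been able to compare it with the very recent preprint [ATI26]. The main contribution claimed here is the algorithm. The proof does not use [Tur26] or its successors.

### Outline

We expand $f$ around a point $x\in[-1,1]^n$, with noise of size $\sigma_j$ in coordinate $j$. A potential $\Phi$ measures the coefficients of this expansion. Initially $\Phi=\Omega(B(f)/\sqrt k)$. Once the noise is polynomially small, a large potential yields a large value of $|f|$. We therefore shrink the noise slowly, over $O(\log k)$ units of time.

The cost of shrinking is governed by a quantity $\Gamma$, which measures how quickly the influences change when $x$ moves. If no single-coordinate move increases $\Phi$, then $\log\Phi$ falls at rate $O(1+\Gamma)$ (Section 4).

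If $\Gamma$ is large, many influences can each be multiplied by $e^{\Omega(\Gamma)}$, though each needs its own shift of $x$. We merge these shifts into a single point at a cost of only $\mathrm{poly}(k)$ (Section 5). So either $\Phi$ can be increased, or $\Gamma=O(\log k)$. The total loss is $e^{O(\log^2k)}$.

Several ingredients have precedents. Bounding sensitivity through Markov's inequality goes back to [NS94, FHKL16], and its relevance to influences was emphasized in [LZ23]. The use of Khintchine's inequality in Lemma 12 follows proofs of multilinear Grothendieck-type inequalities [Ton78]. Steps of size about $1-x_j^2$ are suggested by stochastic localization [Eld13].

## 2. Preliminaries

Assume $\hat f(\emptyset)=0$ and $\sum_S\hat f(S)^2=1$, so that $B(f)\ge1$. Set
$$\varepsilon=\frac1{2k},\qquad\delta=\frac{\varepsilon^2}n,\qquad\mathcal T=\Big\{0,\frac1{2k^2},\frac2{2k^2},\dots,1\Big\}.$$

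### Two standard inequalities

**Lemma 4.** Let $P$ be a polynomial map of degree at most $k$ from $\mathbb R^N$ to a normed space.

(a) If $N=1$, then $\max_{[0,1]}\|P\|\le2\max_{\mathcal T}\|P\|$ and $\|P'(0)\|\le4k^2\max_{\mathcal T}\|P\|$.

(b) The derivative at $w$ in direction $y$ satisfies
$$\|\partial_yP(w)\|\le4k^2\max_{\tau\in\mathcal T,\ \pm}\|P((1-\tau)w\pm\tau y)\|.$$

*Proof.* Markov's inequality states that $\max_{[0,1]}|p'|\le2k^2\max_{[0,1]}|p|$ for real polynomials of degree at most $k$. It extends to normed spaces by duality. Every point of $[0,1]$ is within $1/(4k^2)$ of $\mathcal T$, which gives (a). For (b), write $\partial_y=\frac12(\partial_{y-w}-\partial_{-y-w})$ and apply (a) twice. ∎

If $w$ and $y$ lie in a centrally symmetric convex set, so do all the points in (b).

For any $N$, one can construct a 4-wise independent family $\mathcal E$ of $\mathrm{poly}(N)$ sign vectors in $\{\pm1\}^N$ [ABI86]. For vectors $z_i$ in a Hilbert space,
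$$\mathbb E_{\chi\in\mathcal E}\Big\|\sum_i\chi_iz_i\Big\|\ge\frac1{\sqrt3}\Big(\sum_i\|z_i\|^2\Big)^{1/2}.\tag{1}$$
Indeed, $Z=\|\sum_i\chi_iz_i\|$ satisfies $\mathbb EZ^4\le3(\mathbb EZ^2)^2$, and Hölder's inequality gives $\mathbb EZ^2\le(\mathbb EZ)^{2/3}(\mathbb EZ^4)^{1/3}$.

### States

A *state* is a tuple $w=(w_1,\dots,w_n)$ with $w_j=(x_j,\sigma_j)\in\mathbb R^2$. Its coefficient vector $c(w)$ is defined by
$$f(x_1+\sigma_1y_1,\dots,x_n+\sigma_ny_n)=\sum_Sc_S(w)\,y^S.$$
Thus $c_S(w)=\sigma^S\partial_Sf(x)$. This is a polynomial in $w$ of degree at most $k$, and it vanishes for $|S|>k$.

Identify vectors indexed by subsets of $[n]$ with $(\mathbb R^2)^{\otimes n}$. The two basis vectors of the $j$th factor stand for $j\notin S$ and $j\in S$. Then
$$c(w)=\sum_T\hat f(T)\bigotimes_je_{T,j},\qquad e_{T,j}=\begin{cases}w_j&j\in T,\\(1,0)&j\notin T.\end{cases}\tag{2}$$
Hence, for $2\times2$ matrices $M_j$, the inner product $\langle c(w'),(\bigotimes_jM_j)c(w)\rangle$ is a sum of $m^2$ explicit products. We never write out $c(w)$ in full.

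### The noise profile

For $\beta>0$ and $x\in[-1,1]$, put $r=\sqrt{1-x^2}$ and define
$$\sigma_\beta(x)=\sqrt{\frac{r^3}{r+\beta}},\qquad b=\frac{r^2}{\sqrt{1+\beta r}},\qquad d=\frac\beta{r+\beta}.$$
For $|x|<1$, define also
$$\nu=\frac b{\sigma_\beta(x)},\qquad\gamma(v)=\frac{\sigma_\beta(x+bv)}{\sigma_\beta(x)},\qquad\kappa=\gamma'(0).$$
For $|x|=1$, set $\nu=\kappa=0$ and $\gamma\equiv1$. Let
$$K_\beta=\{(x,\sigma):|x|\le1,\ |\sigma|\le\sigma_\beta(x)\}.$$

**Lemma 5.**

(a) $K_\beta$ is convex and centrally symmetric. If $\beta\le800k^4$, it contains $[-\rho,\rho]^2$, where $\rho:=1/(60k^2)$. If $\beta\ge800k^4$, then $\sigma_\beta\le1/(28k^2)$.

(b) We have $0\le\nu\le1$. For $|v|\le\frac14$, the point $x+bv$ lies in $[-1,1]$, and $\gamma$ and its first three derivatives are $O(1)$, uniformly in $x$ and $\beta$.

(c) For $|x|<1$,
$$\tfrac12\big(\gamma(\varepsilon)^2+\gamma(-\varepsilon)^2\big)-1+\varepsilon^2\nu^2\ \ge\ \tfrac12\varepsilon^2d-O(\varepsilon^3).$$

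*Proof.* (a) The function $\sigma_\beta$ is the geometric mean of the nonnegative concave functions $1-x^2$ and $r/(r+\beta)$, so it is concave. Its maximum is $\sigma_\beta(0)=(1+\beta)^{-1/2}$. The set $K_\beta$ contains $(\pm1,0)$ and $(0,\pm\sigma_\beta(0))$. The claims follow.

(b) Assume $|x|<1$. We have $\nu^2=(r^2+\beta r)/(1+\beta r)\le1$. Since $b\le2(1-|x|)$, the step $bv$ covers at most half the distance to $\pm1$. Therefore
$$\Lambda(v)=\tfrac12\log(1-x-bv)+\tfrac12\log(1+x+bv)$$
has its first three derivatives bounded. Now $\log\sigma_\beta(x+bv)=\frac32\Lambda-\frac12\log(e^\Lambda+\beta)$. The first three derivatives of $\Lambda\mapsto\log(e^\Lambda+\beta)$ are bounded uniformly in $\beta$. Together with $\gamma(0)=1$, this proves (b).

(c) Let $h=\sigma_\beta^2$. Then $1-x^2-h=H(1-x^2,\beta r)$, where $H(p,q)=pq/(p+q)$ is concave. Differentiate twice, drop the Hessian term of $H$, and use $r''=-r^{-3}$. This gives
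$$2+h''\ \ge\ 2H_p+\beta r^{-3}H_q=\frac{\beta(1+2\beta r)}{r(r+\beta)^2}.$$
Thus $b^2(2+h'')/h\ge d$. By (b) and Taylor's theorem, the left side of (c) equals $\frac12\varepsilon^2b^2(2+h'')/h+O(\varepsilon^3)$. ∎

For $x\in[-1,1]^n$, write $w_\beta(x)=(x_j,\sigma_\beta(x_j))_{j\le n}$. A subscript $j$ on $b,d,\nu,\gamma,\kappa$ means evaluation at $x_j$. By (2), replacing $x_j$ by $x_j+b_jv$ acts on the $j$th tensor factor of $c(w_\beta(x))$ by the matrix
$$\begin{pmatrix}1&\nu_jv\\0&\gamma_j(v)\end{pmatrix}.\tag{3}$$

## 3. The potential

In this section, sums over $S$ and the norm $\|c\|_2$ range over $1\le|S|\le k$. For $a\in(0,\infty)^n$, let $a(S)=\sum_{i\in S}a_i$. Define
$$J(c,a)=\sum_ia_i^2+\sum_S\frac{c_S^2}{a(S)^2},\qquad\Phi(c)=\frac12\inf_aJ(c,a).$$
We write $\Phi(w)$ for $\Phi(c(w))$. The function $\Phi$ is positively homogeneous of degree one in $c$, and nondecreasing in each $|c_S|$.

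**Lemma 6.**

(a) If $\sum_{S\ni j}g_S^2\le L$ for every $j$, then $\sum_Sc_Sg_S\le\sqrt{kL}\,\Phi(c)$.

(b) $\Phi(c)\le\sum_i\big(\sum_{S\ni i}c_S^2\big)^{1/2}$.

*Proof.* (a) For every $a$, we have $\sum_Sg_S^2a(S)^2\le kL\sum_ia_i^2$. By Cauchy–Schwarz and AM–GM,
$$\sum_Sc_Sg_S\le\Big(\sum_S\frac{c_S^2}{a(S)^2}\Big)^{1/2}\Big(kL\sum_ia_i^2\Big)^{1/2}\le\tfrac12\sqrt{kL}\,J(c,a).$$

(b) Take $a_i^2=(\sum_{S\ni i}c_S^2)^{1/2}$, passing to a limit if this is zero. Then use $a(S)^{-2}\le\sum_{i\in S}a_i^{-2}$. ∎

Given $c$ and $a$, put
$$q_i=\sum_{S\ni i}\frac{c_S^2}{a(S)^3},\qquad V=\sum_S\frac{c_S^2}{a(S)^2}=\sum_ia_iq_i.$$
An interior minimizer of $J$ satisfies $q_i=a_i$. We need only an approximate version.

**Lemma 7.** If $c=c(w)$ has $\|c\|_2>0$, one can compute in polynomial time $V$ and weights $a$ such that $\max_ia_i/\min_ia_i\le\mathrm{poly}(n,k)$ and
$$q_i\le a_i\ \text{ for all }i,\qquad\sum_ia_i^2\le(1+\delta)V.\tag{4}$$

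*Proof.* By scaling, assume $\|c\|_2=1$. Let $\zeta=\delta/(24nk^2)$, whose reciprocal is an integer. The function $\tilde J(a)=J(c,a)-4\zeta\sum_ia_i$ has partial derivatives $2(a_i-q_i-2\zeta)$.

Start from $a=(1,\dots,1)$. While some $i$ has $|a_i-q_i-2\zeta|>\zeta$, move $a_i$ by $\zeta^5/4$ in the direction of descent.

A weight is lowered only if it exceeds $3\zeta$. It is raised only if $a_i<q_i+\zeta\le a_i^{-3}+\zeta$. So all weights stay in $[\zeta,2]$. In that range $\partial_i^2\tilde J\le8\zeta^{-4}$, so each move lowers $\tilde J$ by at least $\zeta^6/4$. Since $\tilde J$ starts at most $n+1$ and is always at least $-4n\zeta^2$, there are polynomially many moves.

At termination, $q_i\le a_i\le q_i+3\zeta$. Hence $\sum_ia_i^2\le V+6n\zeta$. Also $V\ge1/(4k^2)$, so (4) holds.

All weights are multiples of $\zeta^5/4$. Thus $\sum_{S\ni i}c_S^2z^{4a(S)/\zeta^5}$ is a polynomial in $z$ of polynomially bounded degree. It can be computed from (2), and its coefficients determine $q_i$. ∎

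Write $V(w)$ for the value returned by this procedure, with $V(w)=0$ if $\|c\|_2=0$. From now on, $a$ denotes the weights it returns.

For a function $F(S,i,t)$, define
$$[\![F]\!]=\sum_S\sum_{i\in S}a_i\int_0^\infty F(S,i,t)\,\frac{t^2}2e^{-ta(S)}\,dt.$$
If $F$ depends only on $S$, this equals $\sum_SF(S)/a(S)^2$. In particular, $[\![c_S^2]\!]=V$.

**Lemma 8.** Let $c'$ be any coefficient vector, let $a_i'=(1+\alpha_i)a_i>0$, and let $\theta=\theta(S,t)\in[0,1]$. Then
$$J(c',a')\ \ge\ \Big[\!\!\Big[\,2c_Sc_S'+\theta\Big((c_S'-c_S)^2-2\alpha_i(c_S'^2-c_S^2)+\alpha_i^2c_S^2\Big)\Big]\!\!\Big].$$

*Proof.* Let $\ell_i=1+\alpha_i$. Let $\mathbb E_S$ denote the average over $i\in S$ with weights $a_i/a(S)$. By (4), $\sum_ia_i'^2\ge\sum_ia_iq_i\ell_i^2$. Therefore
$$J(c',a')\ge\sum_S\frac{Z_S}{a(S)^2},\qquad Z_S=c_S^2\,\mathbb E_S\ell_i^2+\frac{c_S'^2}{(\mathbb E_S\ell_i)^2}.$$
Jensen's inequality and AM–GM give $Z_S\ge2c_Sc_S'$. The inequality $u^{-2}\ge3-2u$ for $u>0$ gives
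$$Z_S\ge2c_Sc_S'+(c_S'-c_S)^2+\mathbb E_S\big[-2\alpha_i(c_S'^2-c_S^2)+\alpha_i^2c_S^2\big].$$
Combine the two bounds with weights $1-\theta$ and $\theta$, and integrate. ∎

Taking $\theta=0$ gives
$$\Phi(c')\ge[\![c_Sc_S']\!].\tag{5}$$
With $c'=c$, this and (4) imply
$$V(w)\le\Phi(w)\le(1+\delta)V(w).\tag{6}$$

## 4. The cost of shrinking the noise

In this section and the next, fix $w=w_\beta(x)$ with $V=V(w)>0$, and let $c=c(w)$.

Let $\mathbb P$ and $\mathbb E$ refer to the distribution on triples $(S,i,t)$, with $i\in S$ and $t>0$, whose density is
$$\frac1{2V}\,a_i\,c_S^2\,t^2e^{-ta(S)}.$$
Given $S$, the variables $i$ and $t$ are independent. The index $i$ has probability $a_i/a(S)$, and $ta(S)$ has the Gamma distribution of shape $3$. In particular,
$$\mathbb E[ta(S)]=3,\qquad\mathbb E\frac1{ta_i}=\mathbb E\frac{|S|}{ta(S)}\le\frac k2.\tag{7}$$
The marginal probability of $i$ is $a_iq_i/V\le a_i^2/V$.

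For a pair $(i,t)$ with $q_i>0$, define
$$Q=\sum_{S\ni i}e^{-ta(S)}c_S^2,\qquad\psi_S=Q^{-1/2}e^{-ta(S)/2}c_S\,\mathbf 1[i\in S].$$
Then $\psi$ is a unit vector, and $\psi_S^2$ is the conditional probability of $S$ given $(i,t)$. The pair $(i,t)$ has density $a_it^2Q/(2V)$.

For each $j$, put
$$\omega_j=e^{-ta_j},\qquad N_j=\sum_{S\ni j}\psi_S^2,\qquad X_j=\sum_{S\not\ni j}\psi_S\psi_{S\cup\{j\}}.$$
Finally, define
$$\mu_j=\nu_jX_j+\sqrt{\omega_j}\,\kappa_jN_j\quad(j\ne i),\qquad\mu_i=0,\qquad\Gamma=\sum_j\mu_j^2.$$
All these quantities depend on $(i,t)$ and can be computed from (2). Since $|X_j|\le\sqrt{N_j}$ and $\sum_jN_j\le k$,
$$\mu_j^2=O(N_j),\qquad\Gamma=O(k).\tag{8}$$

Let $\Delta=\mathbb E\sum_{j\in S}d_j=\mathbb E\sum_jd_jN_j$. This is the rate at which the potential can fall when $\beta$ grows.

**Lemma 9.** $\Phi(w_{(1+\varepsilon)\beta}(x))\ge e^{-\varepsilon\Delta/2}\,V$.

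*Proof.* Replacing $\beta$ by $(1+\varepsilon)\beta$ multiplies $c_S$ by
$$\prod_{j\in S}(1+\varepsilon d_j)^{-1/2}\ge\exp\Big(-\frac\varepsilon2\sum_{j\in S}d_j\Big).$$
Apply (5) and Jensen's inequality. ∎

The *neighbours* of $w$ are the $2n$ states $w^{j,\pm}=w_\beta(x\pm\varepsilon b_je_j)$, where $e_j$ is the $j$th unit vector.

**Lemma 10.**
$$\sum_j\big(\Phi(w^{j,+})+\Phi(w^{j,-})-2V\big)\ \ge\ \varepsilon^2V\Big(\frac\Delta2-O(1+\mathbb E\Gamma)\Big).$$

*Proof.* Fix $j$ and $v=\pm\varepsilon$. We drop the subscript $j$ and write $\gamma=\gamma(v)$. By (3), the corresponding neighbour has coefficients
$$c_S'=\gamma c_S\quad(j\in S),\qquad c_S'=c_S+v\nu c_{S\cup\{j\}}\quad(j\notin S).$$
Apply Lemma 8 with $\theta=1$ when $j\in S$, and $\theta=\omega=e^{-ta_j}$ otherwise.

An index $i$ with $q_i=0$ contributes nothing, because $c_S=c_S'=0$ for all $S\ni i$. For other pairs $(i,t)$, write
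$$\langle F\rangle=Q^{-1}\sum_{S\ni i}e^{-ta(S)}F,$$
so that $[\![F]\!]=V\,\mathbb E\langle F\rangle$. Minimizing over $\alpha_i$ separately for each $(i,t)$ gives a bound that does not depend on $a'$:
$$2\Phi(c')\ge V\,\mathbb E\left[2\langle cc'\rangle+\langle\theta(c'-c)^2\rangle-\frac{\langle\theta(c'^2-c^2)\rangle^2}{\langle\theta c^2\rangle}\right].\tag{9}$$

Suppose $i\ne j$. Direct substitution gives
$$\begin{aligned}
\langle cc'\rangle&=1+(\gamma-1)N+v\nu X/\sqrt\omega,\\
\langle\theta(c'-c)^2\rangle&=(\gamma-1)^2N+v^2\nu^2N,\\
\langle\theta(c'^2-c^2)\rangle&=(\gamma^2-1)N+2v\nu\sqrt\omega\,X+v^2\nu^2N,\\
\langle\theta c^2\rangle&=N+\omega(1-N)\ \ge\ \max(N,\omega).
\end{aligned}$$
The first two terms in (9) therefore sum to
$$2+2v\nu X/\sqrt\omega+(\gamma^2-1+v^2\nu^2)N.$$
By Lemma 5(c), the average of this over $v=\pm\varepsilon$ is at least $2+\frac12\varepsilon^2dN-O(\varepsilon^3N)$. If $|x_j|=1$, the same bound holds because $N=0$.

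For the last term, $\gamma^2-1=2\kappa v+O(\varepsilon^2)$ gives
$$\langle\theta(c'^2-c^2)\rangle=2v\sqrt\omega\,\mu+2v(1-\omega)\kappa N+O(\varepsilon^2N).$$
Hence the fraction in (9) is $O\big(\varepsilon^2(\mu^2+(1-\omega)N+\varepsilon^2N)\big)$.

If $i=j$, the integrand in (9) equals $2+(\gamma^2-1)-(\gamma^2-1)^2$. Its average over the two signs is at least $2-O(\varepsilon^2)$.

Combining the two cases, and using $d_j\le1$,
$$\Phi(w^{j,+})+\Phi(w^{j,-})-2V\ge\varepsilon^2V\,\mathbb E\Big[\tfrac12d_jN_j-O\big(\mu_j^2+(1-\omega_j)N_j+\varepsilon N_j+\mathbf 1[i=j]\big)\Big].$$
Now sum over $j$. We have $\varepsilon\sum_jN_j\le1$, and by (7),
$$\mathbb E\sum_j(1-\omega_j)N_j=\mathbb E\sum_{j\in S}(1-e^{-ta_j})\le3.\qquad∎$$

## 5. Increasing the potential when $\Gamma$ is large

Assume $\beta\le800k^4$. Let $s=C_0\lceil\log_2k\rceil$, where $C_0\ge2$ is a large constant fixed in the proof of Proposition 13.

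### Useful indices

Let $a_{\max}=\max_ia_i$, and let $c_1>0$ be a small constant. Call $i$ *useful* if $q_i>0$ and some positive integer multiple $t$ of $c_1/(nka_{\max})$ satisfies
$$ta_i\le2k^2,\qquad t^4Q\ge k^{-4},\qquad\Gamma\ge s.\tag{10}$$
Let $A$ be the set of useful indices. By Lemma 7 there are polynomially many values of $t$ to try, so $A$ can be computed.

**Lemma 11.** If $\sum_{i\in A}a_i^2<V/k$, then $\mathbb E\Gamma\le s+O(1)$.

*Proof.* Fix $i$. As functions of $t$, the vector $\psi$ and the numbers $\log Q$ and $\sqrt{\omega_j}$ are $ka_{\max}$-Lipschitz. Hence $\Gamma$ is $O(nka_{\max})$-Lipschitz. Suppose some real $t$ satisfies
$$ta_i\le k^2,\qquad t^4Q\ge2k^{-4},\qquad\Gamma\ge s+1.$$
If $c_1$ is small enough, rounding $t$ up shows that $i$ is useful.

The first two of these conditions rarely fail. By (7), $\mathbb P(ta_i>k^2)\le3/k^2$ and $\mathbb P(ta_i<k^{-2})\le1/(2k)$. Moreover, by (4),
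$$\mathbb P\big(ta_i\ge k^{-2},\ t^4Q<2k^{-4}\big)\le\frac1V\sum_ia_i\int_{1/(k^2a_i)}^\infty\frac{dt}{k^4t^2}\le\frac2{k^2}.$$
Also $\mathbb P(i\in A)<1/k$ by hypothesis. So $\Gamma<s+1$ outside an event of probability $O(1/k)$. Since $\Gamma=O(k)$ always, the lemma follows. ∎

### Merging many shifts into one

Let $\eta=\rho/(56k^2)=\Theta(k^{-4})$.

**Lemma 12.** Let $(\varphi_i)_{i\in I}$ be real polynomials of degree at most $k$ on $(\mathbb R^2)^n$. Let $w$ and $(w^{(i)})_{i\in I}$ lie in $K_\beta^n$. Suppose there are disjoint sets $B_i\subseteq[n]$ such that
$$\sum_{i:\ j\notin B_i}\|w_j^{(i)}-w_j\|_2^2\le\eta^2\qquad\text{for every }j.$$
Then the procedure below finds $w'\in K_\beta^n$ with
$$\sum_i|\varphi_i(w')|\ge\frac1{18k^2}\sum_i|\varphi_i(w^{(i)})|.$$

*Proof.* Let $\tilde\varphi_i(z)$ be the value of $\varphi_i$ at the state that agrees with $w^{(i)}$ on $B_i$ and with $z$ elsewhere. Let $u_i\in\mathbb R^{2n}$ equal $w^{(i)}-w$ outside $B_i$ and zero on $B_i$. Then $\tilde\varphi_i(w+u_i)=\varphi_i(w^{(i)})$. For each of the $2n$ real coordinates $\ell$, we have $\sum_iu_{i\ell}^2\le\eta^2$.

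*Step 1: remove the small shifts.* For $z\in K_\beta^n$ and $\tau\in[0,1]$, let
$$R(z,\tau)=\sum_i|\tilde\varphi_i(z+\tau u_i)|.$$
Start at $(z,\tau)=(w,1)$. Write $R=R(z,\tau)$, and stop if $R(z,0)\ge R/2$. Otherwise we double $R$ as follows.

Choose signs so that $p(\tau')=\sum_i\pm\tilde\varphi_i(z+\tau'u_i)$ has $p(\tau)=R$. Then $p(\tau)-p(0)\ge R/2$. The mean value theorem and Lemma 4(a) give $\tau'\in\mathcal T$ with $|p'(\tau')|\ge R/4$.

Put $Y_{i\ell}=\partial_\ell\tilde\varphi_i(z+\tau'u_i)$. By Cauchy–Schwarz and (1), some $\chi\in\mathcal E$ satisfies
$$\frac R4\le\eta\sum_\ell\Big(\sum_iY_{i\ell}^2\Big)^{1/2}\le\sqrt3\,\eta\sum_\ell\Big|\sum_i\chi_iY_{i\ell}\Big|.$$
Let $y_\ell=\rho\,\mathrm{sign}(\sum_i\chi_iY_{i\ell})$. Then $y\in K_\beta^n$ by Lemma 5(a), and
$$\sum_i|\partial_y\tilde\varphi_i(z+\tau'u_i)|\ge\frac{\rho R}{4\sqrt3\,\eta}\ge8k^2R.$$
Apply Lemma 4(b) to the $\ell_1$-valued map $z\mapsto(\tilde\varphi_i(z+\tau'u_i))_i$. It gives $z'\in K_\beta^n$ with $R(z',\tau')\ge2R$. Continue from $(z',\tau')$.

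Since $R$ is bounded, the process stops. It stops at a point $z$ with
$$\sum_i|\tilde\varphi_i(z)|\ge\frac12\sum_i|\varphi_i(w^{(i)})|.$$

*Step 2: merge the blocks.* For $\xi\in[0,1]^I$, modify $z$ at random. Independently for each $l\in I$, with probability $\xi_l$, overwrite the coordinates in $B_l$ by those of $w^{(l)}$. Let $P_i(\xi)$ be the expected value of $\varphi_i$ at the resulting state.

The map $P=(P_i)_i$ is multilinear. It has degree at most $k$, since each monomial of $\varphi_i$ meets at most $k$ blocks. Also
$$\tilde\varphi_i(z)=P_i(e_i)=P_i(0)+\partial_iP_i(0).$$
Since $\mathbb E_{\chi\in\mathcal E}[\chi_i\,\partial_\chi P_i(0)]=\partial_iP_i(0)$, some $\chi\in\mathcal E$ has $\|\partial_\chi P(0)\|_1\ge\sum_i|\partial_iP_i(0)|$. Write $\chi=\xi^+-\xi^-$ with $\xi^\pm\in\{0,1\}^I$. Lemma 4(a) gives
$$\sum_i|\tilde\varphi_i(z)|\le(1+8k^2)\max_{\tau\in\mathcal T,\ \pm}\|P(\tau\xi^\pm)\|_1.$$
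The function $\|P\|_1$ is convex in each coordinate. So the best of these points can be rounded to $\{0,1\}^I$, one coordinate at a time, without loss. The rounded point specifies $w'$. ∎

### The improving step

**Proposition 13.** If $\sum_{i\in A}a_i^2\ge V/k$, one can find $x'\in[-1,1]^n$ with $\Phi(w_\beta(x'))\ge4V$.

*Proof.* For each $i\in A$, fix $t_i$ satisfying (10). Write $Q_i,\psi^{(i)},\omega_{ij},N_{ij},\mu_{ij}$ for the quantities attached to $(i,t_i)$. By (10),
$$\sqrt{Q_i}\ge\frac{a_i^2}{4k^6}.\tag{11}$$
Using $e^{-u}\le24u^{-4}$, then (10), and finally (4), we get for every $j$
$$\sum_{i\in A}N_{ij}\le\sum_{i\in A}\frac{24}{t_i^4Q_i}\sum_{S\ni i,j}\frac{c_S^2}{a(S)^4}\le24k^5\sum_{S\ni j}\frac{c_S^2}{a(S)^4}\le24k^5\,\frac{q_j}{a_j}\le24k^5.\tag{12}$$

*Step 1: select indices whose shifts overlap little.* Each coordinate $j$ carries a load, initially zero. It is *full* once its load is at least $\eta^2$.

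Process $A$ in order of decreasing $a_i$. When $i$ is reached, let $W_i$ be the set of coordinates that are not full. Accept $i$ if $\sum_{j\in W_i}\mu_{ij}^2\ge s/2$. In that case, add $\mu_{ij}^2$ to the load of each $j\in W_i$, and let $B_i$ be the set of coordinates that have just become full.

Let $I$ be the set of accepted indices. The sets $B_i$ are disjoint, and
$$\sum_{i\in I:\ j\in W_i\setminus B_i}\mu_{ij}^2<\eta^2\qquad\text{for every }j.\tag{13}$$

Consider a prefix of the order that contains $p$ accepted indices. By (8), at most $O(pk/\eta^2)=O(pk^9)$ coordinates are full at its end. Each rejected index in the prefix has $\sum_{j\text{ full}}\mu_{ij}^2\ge s/2\ge1$. By (8) and (12), each $j$ has $\sum_{i\in A}\mu_{ij}^2=O(k^5)$. So the prefix has length $O(pk^{14})$.

Apply this to the prefixes $\{i\in A:a_i^2>u\}$ and integrate over $u>0$. The result is
$$\sum_{i\in I}a_i^2=\Omega(k^{-14})\sum_{i\in A}a_i^2=\Omega(k^{-15})\,V.\tag{14}$$

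*Step 2: each selected index gains exponentially from its own shift.* Let $\lambda>0$ be a small constant, independent of $C_0$. Fix $i\in I$. Put $z_j=\lambda\mu_{ij}$ for $j\in W_i$, and $z_j=0$ otherwise. Define
$$x_j^{(i)}=x_j+b_j\sqrt{\omega_{ij}}\,z_j,\qquad w^{(i)}=w_\beta(x^{(i)}).$$
For small $\lambda$, Lemma 5(b) applies and gives $\|w_j^{(i)}-w_j\|_2\le|\mu_{ij}|\,\mathbf 1[j\in W_i]$. By (13), these states satisfy the hypothesis of Lemma 12.

Let $D_i=\bigotimes_j\mathrm{diag}(1,\sqrt{\omega_{ij}})$. By (3), the part of $D_ic(w^{(i)})$ supported on sets containing $i$ equals $\sqrt{Q_i}\,(\bigotimes_jA_j)\psi^{(i)}$, where
$$A_j=\begin{pmatrix}1&\nu_jz_j\\0&\gamma_j(\sqrt{\omega_{ij}}\,z_j)\end{pmatrix}=\mathrm{Id}+z_jM_j+O(z_j^2),\qquad M_j=\begin{pmatrix}0&\nu_j\\0&\sqrt{\omega_{ij}}\,\kappa_j\end{pmatrix}.$$
Take the polar decomposition $A_j=U_je^{H_j}$, with $U_j$ orthogonal and $H_j$ symmetric. Then
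$$H_j=\tfrac12\log(A_j^{\mathsf T}A_j)=\tfrac{z_j}2(M_j+M_j^{\mathsf T})+O(z_j^2),\qquad\|U_j-\mathrm{Id}\|=O(|z_j|).$$
We let each of these matrices act on the $j$th tensor factor. By the definition of $\mu$, we have $\langle\psi^{(i)},M_j\psi^{(i)}\rangle=\mu_{ij}$ for $j\ne i$. For $j=i$ we have $z_i=0$.

Define
$$g^{(i)}=D_i\Big(\bigotimes_jU_j\Big)\psi^{(i)},\qquad\varphi_i(w')=\langle g^{(i)},c(w')\rangle.$$
Since $U_i=\mathrm{Id}$, the vector $g^{(i)}$ is supported on sets containing $i$. Jensen's inequality for the spectral measure of the symmetric operator $\sum_jH_j$ gives
$$\begin{aligned}
\varphi_i(w^{(i)})&=\sqrt{Q_i}\,\big\langle\psi^{(i)},e^{\sum_jH_j}\psi^{(i)}\big\rangle\\
&\ge\sqrt{Q_i}\,\exp\Big(\sum_j\langle\psi^{(i)},H_j\psi^{(i)}\rangle\Big)\\
&\ge\sqrt{Q_i}\,\exp\Big((\lambda-O(\lambda^2))\sum_{j\in W_i}\mu_{ij}^2\Big)\ \ge\ \sqrt{Q_i}\,e^{\lambda s/4}.
\end{aligned}$$
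By (11), (14) and Lemma 12, we find $w'\in K_\beta^n$ with
$$\sum_{i\in I}|\varphi_i(w')|=\Omega\big(k^{-23}e^{\lambda s/4}\big)\,V.\tag{15}$$

*Step 3: convert the gain into potential.* Let $\Pi_j$ be the projection onto sets containing $j$. It commutes with the contraction $D_i$ and with every $U_l$ for $l\ne j$. So, by (8),
$$\|\Pi_jg^{(i)}\|\le\|\Pi_jU_j\psi^{(i)}\|\le\sqrt{N_{ij}}+O(|\mu_{ij}|)=O\big(\sqrt{N_{ij}}\big).$$
Let $g=\sum_{i\in I}\mathrm{sign}(\varphi_i(w'))\,g^{(i)}$, restricted to sets of size at most $k$. The restriction does not change the inner product with $c(w')$. Each remaining entry of $g$ has at most $k$ nonzero summands. Hence (12) gives $\sum_{S\ni j}g_S^2=O(k^6)$ for all $j$. By Lemma 6(a),
$$\sum_{i\in I}|\varphi_i(w')|=\langle g,c(w')\rangle\le O(k^{7/2})\,\Phi(w').$$
With (15), this gives $\Phi(w')=\Omega(k^{-27}e^{\lambda s/4})V$. This is at least $4V$ when $C_0$ is large enough.

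Finally, write $w'_j=(x'_j,\sigma'_j)$. Replacing $\sigma_j'$ by $\sigma_\beta(x_j')\ge|\sigma_j'|$ does not decrease any $|c_S|$. So $\Phi(w_\beta(x'))\ge4V$. ∎

## 6. The algorithm

We first show how to finish once the noise is small.

**Lemma 14.** Let $w$ be a state with $x\in[-1,1]^n$ and $|\sigma_j|\le\rho_0:=1/(28k^2)$ for all $j$. One can find $x^*\in\{\pm1\}^n$ with $|f(x^*)|\ge\Phi(w)/(8k^2)$.

*Proof.* Keep $\sigma$ fixed. Define
$$G_i(x)=\big(\sigma^S\partial_S\partial_if(x)\big)_{S\not\ni i},\qquad E(x)=\sum_i\|G_i(x)\|_2.$$
Lemma 6(b) gives $\Phi(w)\le E(x)$. Separating the entry $S=\emptyset$,
$$\|G_i\|_2^2\le(\partial_if)^2+\rho_0^2\sum_j\|\partial_jG_i\|_2^2.$$
By (1) and Lemma 4(b),
$$E(x)\le\|\nabla f(x)\|_1+\sqrt3\,\rho_0\,\mathbb E_{\chi\in\mathcal E}\sum_i\|\partial_\chi G_i(x)\|_2\le\|\nabla f(x)\|_1+\tfrac14\max_{x'}E(x').$$
Here $x'$ ranges over the points $(1-\tau)x\pm\tau\chi$ with $\tau\in\mathcal T$ and $\chi\in\mathcal E$.

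While one of these points has $E(x')>2E(x)$, move to it. When none does, $\|\nabla f(x)\|_1\ge E(x)/2\ge\Phi(w)/2$.

Lemma 4(b), with $y=\mathrm{sign}\,\nabla f(x)$, now gives a point of $[-1,1]^n$ where $|f|\ge\Phi(w)/(8k^2)$. Since $|f|$ is convex in each coordinate, this point can be rounded to a vertex without loss. ∎

**Algorithm.** Start with $x=0$ and $\beta=1/k$. While $\beta<800k^4$, do the following.

1. For $w=w_\beta(x)$, compute the weights $a$, the value $V$, and the set $A$.
2. Take the $2n$ neighbours of $w$ as candidates. If $\sum_{i\in A}a_i^2\ge V/k$, add the state given by Proposition 13.
3. If some candidate $w'$ has $V(w')\ge(1+\delta)V$, move to it. Otherwise, replace $\beta$ by $(1+\varepsilon)\beta$.

When the loop ends, apply Lemma 14 to $w_\beta(x)$.

### Proof of Theorem 1

*The initial value.* At the start, $c_S=(1+1/k)^{-|S|/2}\hat f(S)$, and this factor is at least $e^{-1/2}$. Let $g_S=\hat f(S)/\max_{i\in S}\sqrt{\mathrm{Inf}_i(f)}$ on the support of $\hat f$, and $g_S=0$ elsewhere. Then $\sum_{S\ni j}g_S^2\le1$ for every $j$. Lemma 6(a) and (6) give
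$$V=\Omega\big(B(f)/\sqrt k\big).$$

*The loss when $\beta$ grows.* Suppose an iteration increases $\beta$. Then $\sum_{i\in A}a_i^2<V/k$, since otherwise Proposition 13 and (6) would supply an improving candidate. By Lemma 11, $\mathbb E\Gamma=O(\log k)$.

By (6), every neighbour has $\Phi\le(1+\delta)^2V\le(1+3\delta)V$. So the left side of Lemma 10 is at most $6n\delta V=6\varepsilon^2V$. It follows that $\Delta=O(\log k)$. By Lemma 9 and (6), this iteration multiplies $V$ by at least
$$\frac{e^{-\varepsilon\Delta/2}}{1+\delta}\ge e^{-O(\varepsilon\log k)}.$$

There are $O(\varepsilon^{-1}\log k)$ such iterations, and every other iteration increases $V$. Therefore
$$V\ge e^{-O(\log^2k)}B(f)\tag{16}$$
throughout the run. At the end, Lemma 5(a) shows that Lemma 14 applies. It returns a vertex with $|f(x^*)|\ge e^{-O(\log^2k)}B(f)$.

*Running time.* By (2) and Lemma 6(b), $V\le2^{O(k)}\mathrm{poly}(n,m)$ at every state visited. Each move multiplies $V$ by at least $1+\delta$, while all increases of $\beta$ together lose a factor of at most $e^{O(\log^2k)}$. Since $B(f)\ge1$, the main loop has polynomially many iterations.

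The quantities doubled in Lemmas 12 and 14 are also at most $2^{O(k)}\mathrm{poly}(n,m)$. In our applications they start at values at least $V$. By (16), these inner loops have polynomially many iterations too.

Every search ranges over an explicit set of polynomial size. Every norm and inner product we use is computed from (2), applied to $f$ or to $\partial_if$. Each $g^{(i)}$ is a sum of $m$ product vectors. So $\varphi_i(w')$ is a sum of $m^2$ terms, each a product of at most $k$ linear forms in individual pairs $w_j'$. Its values and derivatives can therefore be computed in polynomial time. The same holds for the expectations $P_i(\xi)$ in Lemma 12, because the expectation of each product factors over the disjoint blocks.

The total time is $\mathrm{poly}(n,m,k)$. ∎
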